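\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{enumitem}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\title[Decay of Massive Dirac Waves with Unbounded Angular Momentum]
{Decay Rates of Massive Dirac Waves \\ with Unbounded Angular Momentum \\
in the Kerr-Newman Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prp}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathfrak{T}}
\newcommand{\scrM}{\mathscr{M}}
\newcommand{\scrN}{\mathscr{N}}
\newcommand{\scrK}{\mathscr{K}}
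\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\thr}{\mathrm{thr}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\begin{abstract}
We study the massive Dirac equation in the non-extreme Kerr-Newman geometry, outside and across
the event horizon, for smooth and compactly supported initial data involving infinitely many
angular modes. The solutions are shown to decay locally like~$t^{-5/6}$ in the quadratic mean,
with an almost periodic profile, and pointwise at least like~$t^{-42/53+\delta}$.
The pointwise rate~$t^{-5/6}$, which Finster, Kamran, Smoller and Yau obtained for finitely many
modes and expected in general, is shown to fail for generic data.
\end{abstract}

\maketitle
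\tableofcontents

\section{Introduction}
Let~$(\scrM,g)$ be the part of the Kerr-Newman space-time outside the Cauchy horizon.
In ingoing coordinates~$(v,r,\vartheta,\varphi)$, its line element is
\begin{align*}
ds^2 &= \frac{\Delta}{\Sigma}\,\big(dv-a\sin^2\vartheta\,d\varphi\big)^2
-2\,dr\,\big(dv-a\sin^2\vartheta\,d\varphi\big) \\
&\qquad -\Sigma\,d\vartheta^2
-\frac{\sin^2\vartheta}{\Sigma}\,\big(a\,dv-(r^2+a^2)\,d\varphi\big)^2 \:,
\end{align*}
where~$\Sigma=r^2+a^2\cos^2\vartheta$ and~$\Delta=r^2-2Mr+a^2+Q^2$. In this space-time we consider
a Dirac particle of mass~$m>0$ and charge~$e$, under the following assumptions:
\begin{itemize}
\item[(i)] The black hole is {\em{non-extreme}}, i.e.~$M>\sqrt{a^2+Q^2}$.
\item[(ii)] At large distances {\em{gravity dominates}} the electrostatic force, i.e.~$mM>|eQ|$.
\end{itemize}
These are the assumptions of~\cite{decay}. They hold in every non-extreme Kerr geometry and
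for every mass. The zeros~$r_-<r_+$ of~$\Delta$ are the Cauchy horizon and the event horizon,
and~$\scrM=\{r>r_-\}$. The level sets of~$t:=v-r$ are spacelike, so that~$\scrM=\R\times\scrN$
with~$\scrN=\{t=0\}$.

Denoting by~$\Dir$ the Dirac operator coupled to the electromagnetic field of the black hole,
we consider for~$t\geq0$ the Cauchy problem
\beq \label{cauchy}
(\Dir-m)\,\psi=0\:,\qquad \psi|_\scrN=\psi_0\in C^\infty_\scrK(\scrN,S\scrM)\:.
\eeq
Here~$\scrK\subset\scrN$ is compact, and~$C^\infty_\scrK$ is the Fr\'echet space of smooth sections
supported in~$\scrK$. The set~$\scrK$ may intersect the event horizon and the interior of the
black hole. The problem has a unique smooth solution. We measure its size in any Hermitian fiber
metric which is independent of~$t$. In the Kerr geometry, $\psi$ is the restriction to~$r>r_-$
of the solution of the boundary value problem for which Finster and R\"oken~\cite{FR}
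constructed a self-adjoint Hamiltonian. They proposed this construction as the basis for an analysis
of the long-time behavior of~$\psi$, and they derived an integral representation in~\cite{hamilton}.

A rate of decay is known in the case of {\em{finitely many angular modes}}. Under this
assumption, Finster, Kamran, Smoller and Yau~\cite{decay} found the rate~$t^{-5/6}$ outside the
event horizon. In~\cite[Section~1]{decay} they stated the expectation that the rate remains the same
for infinitely many modes, and they left open the problem of proving any rate in that case.
We solve this problem. The expectation turns out to be true in the quadratic mean
and false pointwise.

\begin{Thm}[Pointwise decay] \label{thmpoint}
For every compact set~$\scrK\subset\scrN$ and every~$\delta>0$ there are constants~$C$ and~$N$
such that the solution of~\eqref{cauchy} satisfies
\[ \sup_{x\in\scrK}|\psi(t,x)|\leq C\:t^{-\frac{42}{53}+\delta}\:\|\psi_0\|_{C^N}
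\qquad\text{for all~$t\geq1$}\:. \]
More generally, $42/53$ can be replaced by~$1-\alpha$ whenever~$(\alpha,3\alpha)$ is an exponent pair.
\end{Thm}

The notion of an exponent pair is recalled in Section~\ref{seclong}. For the next theorem we set
\[ \Omega_\pm=\frac32\:m^{\frac13}\,\big(2\pi\,(mM\pm eQ)\big)^{\frac23}\:,\qquad
u_q^\pm(t)=t^{-\frac56}\,\exp\Big(\mp i\,\big(mt-\Omega_\pm\,q^{\frac23}\,t^{\frac13}\big)\Big)\:. \]

\begin{Thm}[Asymptotics in the mean] \label{thmmean}
For every compact set~$\scrK\subset\scrN$ there are constants~$C$ and~$N$ such that
\beq \label{meanbound}
\sup_{x\in\scrK}\int_T^\infty|\psi(t,x)|^2\,dt\leq C\:T^{-\frac23}\:\|\psi_0\|_{C^N}^2
\qquad\text{for all~$T\geq1$}\:.
\eeq
Moreover, for every~$x\in\scrN$ there are square summable sequences of
spinors~$(A^\pm_q(x))_{q\in\N}$, depending linearly on~$\psi_0$, such that
\beq \label{profile}
\lim_{q_0\rightarrow\infty}\limsup_{T\rightarrow\infty}\;T^{\frac23}\int_T^\infty
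\Big|\psi(t,x)-\sum_\pm\sum_{q\leq q_0}A_q^\pm(x)\,u_q^\pm(t)\Big|^2dt=0
\eeq
and
\beq \label{parseval}
\lim_{T\rightarrow\infty}T^{\frac23}\int_T^\infty|\psi(t,x)|^2\,dt
=\frac32\:\sum_\pm\sum_{q=1}^\infty|A_q^\pm(x)|^2\:.
\eeq
\end{Thm}

\begin{Thm}[Lower bounds] \label{thmfail}
Suppose that~$\scrK$ contains a shell~$\{r_1\leq r\leq r_2\}$ with~$r_+<r_1<r_2$, and let~$x\in\scrN$
be any point off the axis of symmetry. Then the limit~\eqref{parseval} is positive for an open
and dense set of data in~$C^\infty_\scrK(\scrN,S\scrM)$. For a residual set of data,
\[ \limsup_{t\rightarrow\infty}\;t^{\frac56}\,|\psi(t,x)|=\infty\:. \]
\end{Thm}

Thus the exponent~$5/6$ is exact in the mean. We do not determine the optimal pointwise exponent,
which lies between~$42/53$ and~$5/6$. If the exponent pair conjecture of analytic number theory
holds, then Theorem~\ref{thmpoint} gives the rate~$t^{-5/6+\delta}$, and Theorem~\ref{thmfail}
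shows that~$\delta$ cannot be zero.

We end the introduction by relating these results to earlier work and by outlining the proof.
For massless Dirac fields the mechanism of decay is different (see~\cite{MZ}).
For massive fields, the following is known:
\begin{itemize}[leftmargin=2em]
\item[(i)] For Dirac waves with arbitrary angular dependence in the exterior Kerr-Newman geometry,
local decay without a rate was proved in~\cite{tkerr}.
\item[(ii)] For a fixed angular mode of the Klein-Gordon equation in spherical symmetry, the
rate~$t^{-5/6}$ was predicted by Koyama and Tomimatsu~\cite{KT} and proved by Pasqualotto,
Shlapentokh-Rothman and Van de Moortel~\cite{PSV}. The latter authors found a series over~$q$
of the type in~\eqref{profile}, and they point out that the asymptotic formula in~\cite{decay} has
only one such term. We do not use the asymptotics of~\cite{decay}.
\item[(iii)] The closest result is due to Shlapentokh-Rothman and Van de Moortel~\cite{SV}. For the
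Klein-Gordon equation in the Reissner-Nordstr\"om geometry, they summed over all modes and obtained
the pointwise rate~$t^{-5/6+1/23}$, as well as~$t^{-5/6+\delta}$ under the exponent pair conjecture
(note that~$42/53>5/6-1/23$). For the Proca equation in the same geometry, logarithmic decay is
obtained in~\cite{gunara}. Both papers rely on spherical symmetry.
\item[(iv)] In the Kerr geometry, the Klein-Gordon equation has exponentially growing solutions for
an open set of masses~\cite{SR}. Hence our theorems are false for scalar fields.
\end{itemize}

The main obstacle is that massive particles have stable orbits. A mode of angular
momentum~$\Lambda$ has infinitely many resonances which accumulate at the
frequencies~$\omega=\pm m$. They are localized at~$r\gtrsim\Lambda^2$, behind a barrier whose
transmission probability~$\varepsilon$ is at most~$e^{C\Lambda}\Lambda^{-\Lambda}$.
From~\cite{SV} we take the idea that such a factor compensates any loss of order~$e^{C\Lambda}$,
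and the idea of estimating the resonant contribution by exponent pairs.

Our strategy is to split up the radial resolvent into a regular part, where we may lose powers
of~$\Lambda$, and a resonant part, where we may lose~$e^{C\Lambda}$. Neither part requires an
analysis of turning points. The regular part is controlled by an estimate which only uses that the
classically forbidden region is connected (Section~\ref{secbvp}). It is based on currents adapted to
the frequency, in the spirit of~\cite{DRS}. The resonant part is computed exactly from the monodromy
of the radial equation around~$r=\infty$ (Sections~\ref{secinf} and~\ref{secres}).
We then find that the profile of a single mode has Fourier coefficients of
size~$\varepsilon\,q^{1/3}(1-\varepsilon)^{q/2}$. Their $\ell^2$-norm is of
order~$\varepsilon^{1/6}$, which leads to Theorem~\ref{thmmean}. Their $\ell^1$-norm is of
order~$\varepsilon^{-1/3}$, which leads to Theorem~\ref{thmfail}. In this last step we use the linear
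independence of the frequencies, much as Ingham~\cite{ingham} did in the circle problem.

\section{Separation of Variables} \label{secsep}
We use the separated form of the Dirac equation due to Chandrasekhar and Page
(see~\cite{chandra, page, tkerr}), in a principal null frame which is regular across the event horizon.
After a smooth and invertible transformation which is independent of~$v$, the wave function becomes
a pair~$\Psi=(\Psi_+,\Psi_-)$ of spinor fields on the unit sphere, depending on~$v$ and~$r$.
The Dirac equation reads
\beq \label{system}
\begin{split}
\Big(\Delta\partial_r+\frac{\Delta'}{2}+2(r^2+a^2)\,\partial_v+2a\,\partial_\varphi-2ieQr\Big)\Psi_+
-(\A+imr)\,\Psi_-&=0 \\
-\partial_r\Psi_-+(\A-imr)\,\Psi_+&=0\:,
\end{split}
\eeq
where~$\A=\A(i\partial_v)$ and
\begin{align*}
\A(\omega)&=\Dir_{S^2}+a\omega\sin\vartheta\:\sigma_1+am\cos\vartheta\:\sigma_3\:, \\
\Dir_{S^2}&=-i\sigma_2\Big(\partial_\vartheta+\frac{\cot\vartheta}{2}\Big)
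+\frac{i\sigma_1}{\sin\vartheta}\:\partial_\varphi\:.
\end{align*}
Here the~$\sigma_j$ are the Pauli matrices, and~$\Dir_{S^2}$ is the Dirac operator of the sphere.
For~$Q=0$, this is the system in~\cite[Section~II]{hamilton}
with~$\Psi_+=(\mathscr{H}_1,\mathscr{J}_2)$ and~$\Psi_-=r_+(\mathscr{J}_1,\mathscr{H}_2)$.
It suffices to prove our theorems for~$\Psi$.

In the coordinates~$(t,r,\vartheta,\varphi)$, the system~\eqref{system} is symmetric hyperbolic.
The coefficient of~$\partial_t$ is the matrix
\[ \T=\begin{pmatrix}2(r^2+a^2)-\Delta&-ia\sin\vartheta\:\sigma_1\\ ia\sin\vartheta\:\sigma_1&1\end{pmatrix}, \]
which is positive definite for~$r>r_-$. We fix~$r_0\in(r_-,r_+)$ with~$\scrK\subset\{r>r_0\}$.
Current conservation gives
\beq \label{current}
\frac{d}{dt}\int_{r_0}^\infty\!\!\int_{S^2}\la\Psi,\T\Psi\ra
=\int_{S^2}\big(\Delta\,|\Psi_+|^2-|\Psi_-|^2\big)\Big|_{r=r_0}\leq0\:.
\eeq
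We also fix a large radius~$R$ such that~$\scrK\subset\{r<R\}$ and such that for~$0\leq t\leq1$,
all solutions of~\eqref{cauchy} vanish in~$\{r\geq R-1\}$.

The conjugation~$\Psi\mapsto(-\sigma_1\overline{\Psi_+},\sigma_1\overline{\Psi_-})$ maps solutions
of~\eqref{system} to solutions with the opposite charge~$e$, and it reverses the sign of the
frequency. Therefore, it will be enough to analyze frequencies~$\omega\geq0$.

On the spinors proportional to~$e^{-ik\varphi}$ with~$k\in\Z+\frac12$, the operator~$\Dir_{S^2}$ has
the simple eigenvalues~$n\in\Z$ with~$|n|>|k|$. We refer to such a pair~$(k,n)$ as a {\em{mode}}.
A dot always denotes the derivative with respect to~$\omega$.

\begin{Lemma} \label{lemmaang}
For~$\omega\in\R$, the operator~$\A(\omega)$ has an orthonormal eigenbasis~$Y_{kn}(\omega)$ with
eigenvalues~$\lambda_{kn}(\omega)$, both real analytic in~$\omega$. They satisfy
\beq \label{lambda}
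|\lambda_{kn}-n|\leq|a|\,(|\omega|+m)\:,\qquad|\dot\lambda_{kn}|\leq|a|
\eeq
and, for every~$j\in\N$ and every smooth spinor field~$\Phi$ on~$S^2$,
\beq \label{Yest}
\|Y_{kn}\|_{H^j}\leq C_j\,(|n|+|\omega|)^j\:,\qquad
|\la Y_{kn},\Phi\ra|\leq C_j\:\frac{(1+|\omega|)^j}{|n|^j}\:\|\Phi\|_{H^j}\:.
\eeq
On a compact $\omega$-interval, every derivative of~$\lambda_{kn}-n$ is bounded uniformly in the mode,
and~\eqref{Yest} also holds for every $\omega$-derivative of~$Y_{kn}$.
\end{Lemma}
\begin{proof}
We fix~$k$, set~$\mathcal{B}=\A(\omega)-\Dir_{S^2}$ and consider~$\Dir_{S^2}+s\mathcal{B}$
for~$0\leq s\leq1$. For two eigenfunctions with the same eigenvalue, the
Wronskian~$\sin\vartheta\,\det(Y,\tilde Y)$ is independent of~$\vartheta$ and vanishes at the poles.
Hence the eigenvalues are simple and never cross. Analytic perturbation theory~\cite{kato} gives the
labeling by~$n$, the analyticity and~\eqref{lambda}. We choose~$e^{ik\varphi}Y_{kn}$ to be real.
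The first inequality in~\eqref{Yest} is elliptic regularity. The second is trivial
if~$|n|\leq2|a|(|\omega|+m)$, and otherwise it follows from
\beq \label{ibp}
\la Y_{kn},\Phi\ra=\lambda_{kn}^{-j}\,\la Y_{kn},\A(\omega)^j\,\Phi\ra\:.
\eeq

Now let~$\omega$ be bounded. The anti-commutator
$\{\Dir_{S^2},\mathcal{B}\}=2a\omega k-i\sigma_2\,(\partial_\vartheta\mathcal{B})$
differs from~$2a\omega k$ by a uniformly bounded operator. Therefore,
\[ \frac{d}{ds}\,\lambda^2=\big\la Y,\{\Dir_{S^2}+s\mathcal{B},\mathcal{B}\}\,Y\big\ra=2a\omega k+O(1)\:, \]
and thus~$\lambda_{kn}^2=n^2+2a\omega k+O(1)$. It follows that for large~$|n|$, the distance
from~$\lambda_{kn}$ to the other eigenvalues with the same~$k$ is at least~$1/2$. For the finitely many
remaining modes, this distance is bounded below by compactness. The perturbation formulas now bound
all $\omega$-derivatives of~$\lambda_{kn}-n$, and those of~$Y_{kn}$ in~$L^2$. The last claim follows by
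differentiating~\eqref{ibp} and the eigenvalue equation.
\end{proof}

The ansatz~$\Psi=e^{-i\omega v}X(r)\otimes Y_{kn}$ reduces~\eqref{system}, with a source term,
to the {\em{radial equation}}
\beq \label{radial}
\begin{split}
\Delta X_+'+\Big(\frac{\Delta'}{2}-2iK\Big)X_+-(\lambda+imr)\,X_-&=f_+ \\
-X_-'+(\lambda-imr)\,X_+&=f_-\:,
\end{split}
\eeq
where~$K=\omega\,(r^2+a^2)+ak+eQr$ and~$\lambda=\lambda_{kn}(\omega)$. Until further notice, we
regard~$\omega$, $k$ and~$\lambda$ as independent real parameters.

The positive constants~$C$ and~$c$ may change from line to line. They are independent
of~$\omega,k,\lambda,n,t$ and of the initial data. We call a family of functions, which depends on a
parameter~$\Lambda\geq1$, {\em{moderate}} if the functions and each of their derivatives with respect
to~$\omega$ and~$\lambda$ are bounded by~$C\Lambda^C$. We call it {\em{tame}} if they are bounded
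by~$e^{C\Lambda}$. In both cases, $C$ may depend on the order of the derivative.

\section{A Radial Boundary Value Problem} \label{secbvp}
A solution of~\eqref{radial} with continuous~$f$ is called {\em{regular}} if it is continuous
at~$r_+$. For such a solution, the first equation is equivalent to
\beq \label{volterra}
X_+(r)=\int_{r_+}^r\exp\bigg(-\int_s^r\frac{\Delta'/2-2iK}{\Delta}\bigg)\:
\frac{(\lambda+ims)\,X_-(s)+f_+(s)}{\Delta(s)}\:ds\:.
\eeq
The exponential has the modulus~$|\Delta(s)/\Delta(r)|^{1/2}$. Hence for~$r\in[r_0,R]$,
\beq \label{Xplus}
|X_+(r)|\leq C\,\max\big((1+|\lambda|)\,|X_-|+|f|\big)\:,
\eeq
where the maximum is taken between~$r_+$ and~$r$. Integrating the second equation, we obtain a
contraction on the interval~$|r-r_+|\leq c\,(1+|\lambda|)^{-2}$. Thus for every value of~$X_-(r_+)$
there is a unique regular solution, and on this interval
\beq \label{near}
|X_-|\leq2\,|X_-(r_+)|+C\,\sup|f|\:.
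\eeq
The same construction works for nearby complex parameters, so that the solution is analytic
in~$(\omega,\lambda)$. Applying Gr\"onwall's inequality to~$(|\Delta|^{1/2}|X_+|,|X_-|)$ and using
that~$|\Delta|^{-1/2}$ is locally integrable, we also get
\beq \label{gronwall}
\sup_{[r_0,R]}|X|\leq e^{C(1+|\lambda|)}\,\big(|X_-(r_+)|+\sup|f|\big)\:.
\eeq

For two solutions~$X,\tilde X$ with sources~$f,\tilde f$, the {\em{flux}} satisfies
\beq \label{flux}
J(X,\tilde X):=\overline{X_-}\tilde X_--\Delta\,\overline{X_+}\tilde X_+\:,\qquad
J(X,\tilde X)'=-\la X,\tilde f\ra-\la f,\tilde X\ra\:.
\eeq
We write~$J(X)=J(X,X)$. We denote by~$h$ the regular solution of the homogeneous equation
with~$h_-(r_+)=1$. Then~$J(h)\equiv1$, and in particular~$|h_-|\geq1$ for~$r\geq r_+$.

In the exterior region we set~$y=\sqrt\Delta\,X_+$. Then
\beq \label{yeq}
y'=\frac{2iK}{\Delta}\:y+\frac{\lambda+imr}{\sqrt\Delta}\:X_-+\frac{f_+}{\sqrt\Delta}\:,\qquad
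X_-'=\frac{\lambda-imr}{\sqrt\Delta}\:y-f_-\:.
\eeq
We write~$\lambda+imr=\mu e^{i\beta}$ with~$\mu>0$, so that~$\beta'=m\lambda/\mu^2$, and introduce
\[ b=\frac{\mu}{\sqrt\Delta}\:,\qquad S=\mu\sqrt\Delta\:,\qquad
\tilde K=K-\frac{\Delta\beta'}{2}\:,\qquad V=\frac{\tilde K}{S}\:. \]
The real functions defined by~$p_0=|y|^2+|X_-|^2$ and~$p_1+ip_2=2e^{-i\beta}\,y\,\overline{X_-}$
satisfy~$p_0^2=p_1^2+p_2^2+J(X)^2$. If~$f=0$, then~\eqref{yeq} gives
\beq \label{peq}
p_0'=2b\,p_1\:,\qquad p_1'=2b\,(p_0-Vp_2)\:,\qquad p_2'=2bV\,p_1\:.
\eeq
We refer to the set~$\{r>r_+:|V(r)|<1\}$ as the {\em{barrier}}. In what follows, the empty set
counts as an interval.

\begin{Prp} \label{prpapriori}
Let~$\rho\geq R$ and~$B\geq2+|\omega|+|k|+|\lambda|+\rho$. Assume that the intersection of the barrier
with~$(r_+,\rho]$ is an interval, and that~$z\in\C$ satisfies one of the following conditions:
\begin{itemize}[leftmargin=2.5em]
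\item[{\rm{(A)}}] $|z|\leq1-1/B$.
\item[{\rm{(B)}}] $|z|=1$, $\re(e^{i\beta(\rho)}z)\leq0$, and~$\rho$ lies in the barrier.
\end{itemize}
Then every regular solution of~\eqref{radial} on~$[r_0,\rho]$ satisfies
\[ \sup|X|\leq CB^C\,\Big(\sup|f|+\big|X_-(\rho)-z\,y(\rho)\big|\Big)\:. \]
\end{Prp}
\begin{proof}
Let~$d$ be the expression in the large brackets, and set~$\E=d\,(d+\sup|X|)$. We write~$\lesssim$ for
an inequality up to a factor~$CB^C$. It suffices to show that~$|X|^2\lesssim\E$ everywhere.
Integrating~\eqref{flux} from~$r_+$ to~$\rho$ gives
\[ |X_-(r_+)|^2+(1-|z|^2)\,|y(\rho)|^2\lesssim\E\:. \]
For~$r<r_+$ we have~$\Delta<0$, and thus~$|X_-|^2\leq J(X)\lesssim\E$. In view of~\eqref{Xplus}
and~\eqref{near}, the claim holds on~$[r_0,r_*]$, where~$r_*=r_++cB^{-2}$. In case~(A) it also holds
at~$\rho$. On~$[r_*,\rho]$ the functions~$b$, $|V|$ and~$\Delta^{\pm1}$ are~$\lesssim1$, and the
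equations~\eqref{peq} hold up to errors of modulus~$\lesssim\E$.

The complement of the barrier in~$[r_*,\rho]$ consists of at most two closed intervals. Each of them
contains~$r_*$ or, in case~(A), the point~$\rho$. On such an interval we
set~$\tau=(1+\int_{r_*}^\rho b)^{-2}$ and consider
\[ \mathcal{Q}=(|V|+\tau)\,p_0-\sgn(V)\,p_2\:. \]
Since~$|V|\geq1$ and~$p_0^2\geq p_1^2+p_2^2$, the Schwarz inequality yields
\[ \mathcal{Q}\geq(|V|+\tau-1)\,p_0\qquad\text{and}\qquad
\mathcal{Q}\geq\sqrt{(|V|+\tau)^2-1}\:|p_1|\geq\sqrt{2\tau}\:|p_1|\:. \]
Up to the error terms, $\mathcal{Q}'=|V|'\,p_0+2\tau b\,p_1$. Therefore,
\[ |\mathcal{Q}'|\leq\Big(\frac{|V'|}{|V|+\tau-1}+\sqrt{2\tau}\:b\Big)\,\mathcal{Q}+CB^C\E\:. \]
The function~$V^2$ is rational in~$r$ of bounded degree, so that~$|V|$ has a bounded number of
intervals of monotonicity. Hence the integral of the bracket is at most~$C\log B$.
Gr\"onwall's inequality shows that~$p_0\lesssim\E$ outside the barrier.

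Let~$[s_1,s_2]$ be the closure of the part of the barrier in~$[r_*,\rho]$. We know
that~$p_0(s_1)\lesssim\E$, and in case~(A) also that~$p_0(s_2)\lesssim\E$. Since~$|V|\leq1$
on~$[s_1,s_2]$, we have~$-p_1'\lesssim\E$ there. Let~$r\in[s_1,s_2]$, and consider case~(A).
If~$p_1(r)\leq0$, then~$p_1\lesssim\E$ on~$[s_1,r]$, and integrating the equation for~$p_0$ from~$s_1$
gives~$p_0(r)\lesssim\E$. If~$p_1(r)>0$, then~$-p_1\lesssim\E$ on~$[r,s_2]$, and we integrate
from~$s_2$ instead. In case~(B) we have~$s_2=\rho$, and the assumption on~$z$
gives~$p_1(\rho)\lesssim\E$. Thus~$p_1\lesssim\E$ on all of~$[s_1,s_2]$, and we integrate from~$s_1$.
\end{proof}

We next determine when the barrier is connected. We set~$\kappa^2=\omega^2-m^2$.

\begin{Lemma} \label{lemmabarrier}
There is~$\omega_0>m$ such that for~$|\omega|\geq\omega_0$ and all real~$k$ and~$\lambda$, the barrier
is an interval. Moreover, if~$R$ is sufficiently large, there are constants~$c_0,c_1,C_0,\Lambda_0$
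such that for~$|\omega|\leq2\omega_0$, $\lambda=\lambda_{kn}(\omega)$ and~$\Lambda:=|n|\geq\Lambda_0$,
the following statements hold:
\begin{itemize}[leftmargin=2.5em]
\item[{\rm{(i)}}] $|V|\leq1/2$ on~$[R,c_0\Lambda]$.
\item[{\rm{(ii)}}] If~$|\kappa^2|\Lambda^2\geq C_0$, the barrier is an interval. If in
addition~$\kappa^2<0$, it contains~$[R,\infty)$.
\item[{\rm{(iii)}}] If~$|\kappa^2|\Lambda^2\leq2C_0$, the intersection of the barrier
with~$(r_+,c_1\Lambda^2]$ is an interval which contains~$[R,c_1\Lambda^2]$.
\end{itemize}
\end{Lemma}
\begin{proof}
The barrier is the set where both~$S+\tilde K$ and~$S-\tilde K$ are positive.
From~$2m|\lambda|r\leq\mu^2$ we get~$|\partial_r^j(\Delta\beta')|\leq Cr^{1-j}$ for~$j\leq2$.
Thus, uniformly in~$\omega$, $k$ and~$\lambda$,
\[ \tilde K=\omega\,(r^2+a^2)+ak+O(r)\:,\qquad\tilde K'=2\omega r+O(1)\:,\qquad
\tilde K''=2\omega+O(1)\:. \]
Setting~$s=((M^2-a^2-Q^2)/\Delta)^{1/2}$, we have~$(\sqrt\Delta)'=\sqrt{1+s^2}$
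and~$(\sqrt\Delta)''=-s^2/\sqrt\Delta$. Since~$\mu\geq mr\geq m\sqrt\Delta$, $0\leq\mu'\leq m$
and~$\mu''\leq m/r$, it follows that
\[ S'\geq|\lambda|\qquad\text{and}\qquad S''\leq-ms^2+2m\,(1+s)+m\leq4m\:. \]
For large positive~$\omega$, the function~$S+\tilde K$ is therefore increasing, whereas~$S-\tilde K$ is
concave. For large negative~$\omega$ their roles are interchanged. This proves the first claim.

Now let~$|\omega|\leq2\omega_0$, so that~$|\lambda|=\Lambda+O(1)$ and~$|k|<\Lambda$. If~$c_0$ is small,
both functions~$S\pm\tilde K$ are increasing on~$(r_+,c_0\Lambda]$. For large~$r$ we also
have~$|V|\leq C\,(r/\Lambda+1/r)$. This gives~(i), and it shows that the part of the barrier
in~$(r_+,c_0\Lambda]$ is an interval. For~$r\geq c_0\Lambda$, the barrier is the set
where~$D:=(\tilde K^2-S^2)/r^2$ is negative. In this region~$k$ and~$\lambda$ are~$O(r)$, so that for
a suitable constant~$C_1$,
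\[ |D-\kappa^2r^2+\lambda^2|\leq C_1r\:,\qquad|D'-2\kappa^2r|\leq C_1\:. \]
If~$\kappa^2\lambda^2\leq-C_1^2$, then~$D\leq-2|\kappa\lambda|r+C_1r<0$ throughout.
If~$\kappa^2\lambda^2>2C_1^2$, then~$\kappa^2r>C_1$ at every zero of~$D$, because
otherwise~$\lambda^2\leq2C_1r\leq2C_1^2/\kappa^2$. Hence~$D'>0$ at every zero, and~$D$ changes sign at
most once. This proves~(ii). Finally, in the situation of~(iii) we
have~$D\leq(2C_0c_1^2+C_1c_1)\Lambda^2-\lambda^2$ on~$[c_0\Lambda,c_1\Lambda^2]$, which is negative
for small~$c_1$.
\end{proof}

\section{The Boundary Condition at Infinity} \label{secinf}
In this section~$f=0$ and~$\omega\geq0$. We let~$\Lambda\geq1$ be any number such
that~$|\omega|+|k|+|\lambda|$ is at most a fixed multiple of~$\Lambda$. We consider complex~$r$
with~$|r|\geq C\Lambda$, and a real base point~$\rho$ in this region. Eliminating~$X_+$
from~\eqref{radial} and setting
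\[ u=X_-\,\exp\int_\rho^r\Big(\frac d2-\frac{iK}{\Delta}\Big)\:,\qquad
d(r):=\frac{im}{\lambda-imr}+\frac{\Delta'}{2\Delta}=O\Big(\frac{\Lambda}{|r|^2}\Big)\:, \]
we obtain the equation~$u''+Wu=0$ with the rational potential
\beq \label{W}
\begin{split}
W&=\frac{K^2}{\Delta^2}-\frac{\lambda^2+m^2r^2}{\Delta}
+\bigg[\frac{idK}{\Delta}+i\Big(\frac K\Delta\Big)'-\frac{d^2}{4}-\frac{d'}{2}\bigg] \\
&=\kappa^2+\frac{2\gamma}{r}+O\Big(\frac{\Lambda^2}{|r|^2}\Big)\:,\qquad\qquad
\gamma:=M\,(2\omega^2-m^2)+\omega eQ\:.
\end{split}
\eeq
The square bracket is part of the error term. By assumption, $\gamma(m)=m\,(mM+eQ)$ is positive,
and~$\gamma$ is increasing for~$\omega\geq m$.

We recall a classical fact on irregular singular points (see~\cite[Chapter~7, \S2]{olver}).
For either root~$\kappa\neq0$ of~$\omega^2-m^2$, there is a solution with
\beq \label{olver}
u=e^{i\kappa r}\,r^{i\gamma/\kappa}\,\big(1+O(1/r)\big)
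\quad\text{in closed subsectors of}\quad-\pi<\arg(\kappa r)<2\pi\:.
\eeq
It is locally holomorphic in~$(\omega,\lambda)$. Up to a factor, it is the only solution which decays
along a ray on which~$\im(\kappa r)\rightarrow+\infty$. We need no uniformity in these statements.
We call the solution {\em{outgoing}} if~$\kappa$ is the root with~$\im\kappa>0$ for~$\im\omega>0$,
extended continuously to the real axis. For~$|\omega|<m$, the outgoing solution decays exponentially
as~$r\rightarrow+\infty$, so that its flux vanishes. We set
\[ z=\frac{X_-(\rho)}{y(\rho)}\quad\text{for the outgoing solution}\:,\qquad
\nu=\frac{\gamma}{\sqrt{m^2-\omega^2}}\quad\text{for~$\omega<m$}\:. \]

\begin{Prp} \label{prpinf}
There are constants~$L,L'\geq R$ and a small constant~$c_2>0$ with the following properties.
\begin{itemize}[leftmargin=2.5em]
\item[{\rm{(i)}}] Let~$\rho=L\Lambda^2$. For~$\omega\geq m-2c_2\Lambda^{-2}$ there is a smooth and
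moderate function~$z_*$ with~$|z_*|\leq1-c/\Lambda$, such that~$z=z_*$ for~$\omega>m$.
\item[{\rm{(ii)}}] For~$\rho=L\Lambda^2$ and~$m-2c_2\Lambda^{-2}\leq\omega<m$,
\beq \label{zform}
z=\frac{z_*+\zeta}{1+\overline{z_*}\,\zeta}\qquad\text{with}\qquad\zeta=e^{2\pi i\nu+i\phi}\:,
\eeq
where~$\phi$ is real, smooth up to~$\omega=m$, and tame.
\item[{\rm{(iii)}}] For~$\rho=L'\Lambda^2$ and~$0\leq\omega\leq m-c_2\Lambda^{-2}$, the function~$z$ is
moderate, and~$|z|=1$.
\end{itemize}
\end{Prp}
\begin{proof}
For~(i) and~(iii) we work on a ray~$r=\rho+\varpi s$, $s\geq0$, and set~$P^2=\kappa^2+2\gamma/r$.
We claim that the direction~$\varpi$ and the root~$P$ can be chosen such that
\beq \label{Pest}
|P|^2\geq c\:\frac{1+|\gamma|}{|r|}\qquad\text{and}\qquad\im(\varpi P)\geq\frac{|P|}{\sqrt2}\:,
\eeq
with~$c$ independent of~$L$ and~$L'$. In case~(i) we take~$\varpi=e^{3\pi i/4}$. Given~$L$, we
choose~$c_2$ so small that~$\gamma\geq\gamma(m)/2$ and~$\kappa^2\geq-\gamma/(2\rho)$. Then~$P^2>0$
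for~$s=0$ and~$\im P^2<0$ for~$s>0$. We can thus take~$\arg P\in[-\pi/2,0]$, giving the second
inequality. Where~$\arg r\geq\pi/2$, we have~$|\im P^2|\geq\sqrt2\,\gamma/|r|$.
Where~$\arg r\leq\pi/2$, we have~$|r|\leq\rho$ and~$\re(1/r)\geq0$, and
therefore~$|P|^2\geq\gamma/|r|$. In case~(iii) we take~$\varpi=1$ and choose~$L'\geq L$ so large
that~$-\kappa^2\rho\geq4|\gamma|+2$. Then~\eqref{Pest} holds with~$P\in i\R^+$.

The ansatz~$u'/u=iP\,(1+\xi)$ leads to the Riccati equation
\[ \frac{d\xi}{ds}=\mathcal{R}(s,\xi):=\varpi\,\Big(-2iP\xi-iP\xi^2-\frac{P'}{P}\,(1+\xi)
+i\,\frac{W-P^2}{P}\Big)\:. \]
By~\eqref{W} and~\eqref{Pest}, we have~$|P'|+|W-P^2|\leq CL^{-1/2}|P|^2$. We fix~$L$ so large that
\[ |\mathcal{R}(s,0)|\leq\frac{|P|}{10}\qquad\text{and}\qquad
\re\partial_\xi\mathcal{R}\geq\frac{|P|}{2}\quad\text{for~$|\xi|\leq\frac14$}\:. \]
Then the disc~$|\xi|\leq1/4$ is invariant under the flow in the direction of decreasing~$s$, and the
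flow contracts distances by the factor~$\exp(-\frac12\int|P|)$. Hence the solutions with~$\xi(s_0)=0$
converge as~$s_0\rightarrow\infty$ to a solution in this disc. Their derivatives with respect
to~$(\omega,\lambda)$ vanish at~$s_0$ and satisfy linear equations with the
coefficient~$\partial_\xi\mathcal{R}$. Since~$|r|$ is comparable to~$\rho+s$
and~$|P|\geq c\,|r|^{-1/2}$, we have for every~$j\geq0$
\[ \int_s^\infty\exp\Big(-\frac12\int_s^{s'}|P|\Big)\,(\rho+s')^j\,ds'\leq C_j\,(\rho+s)^{j+1}\:. \]
By induction on the order, the sources of the linear equations, and thus their solutions, are bounded
by powers of~$\Lambda\,(\rho+s)$, uniformly in~$s_0$. Therefore, the limit~$\xi(0)$ is smooth and
moderate.

Let~$u_*$ be the corresponding solution of~$u''+Wu=0$, and let~$z_*$ be its ratio~$X_-/y$ at~$\rho$.
The second equation in~\eqref{radial} gives
\beq \label{zstar}
\frac{1}{z_*}=\frac{\sqrt\Delta}{\lambda-imr}\,
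\Big(\frac{iK}{\Delta}+iP\,(1+\xi)-\frac d2\Big)\bigg|_{r=\rho}\:.
\eeq
If~$\kappa\neq0$, then~$u_*$ decays exponentially along the ray. It is thus outgoing in case~(iii),
and in case~(i) if~$\omega>m$. This proves~(iii). In case~(i), for large~$L$ we have
at~$r=\rho$ the inequalities~$K>0$, $|d|\leq P/2$
and~$K^2/\Delta^2-b^2=P^2+O(\Lambda^2/\rho^2)\geq0$. Hence~\eqref{zstar}
yields~$|z_*|^{-1}\geq1+P/(2b)\geq1+c/\Lambda$. This proves~(i).

For the proof of~(ii), we write~$\kappa^2=-\sigma^2$ with~$\sigma>0$ and normalize~$u_*$
by~$(y,X_-)(\rho)=(1,z_*)$. Since~$u_*$ decays in the direction~$\arg r=3\pi/4$, it is a multiple of
the solution~\eqref{olver} with~$\kappa=-i\sigma$. Thus
\beq \label{ustar}
u_*=\text{const}\cdot e^{\sigma r}\,r^{-\nu}\,\big(1+O(1/r)\big)\qquad\text{for}\qquad
-\frac\pi2<\arg r<\frac{5\pi}{2}\:.
\eeq
As~$W$ is single-valued, $\tilde u(r):=u_*(e^{2\pi i}r)$ is again a solution. By~\eqref{ustar}, the
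growing terms in~$u_*-e^{2\pi i\nu}\tilde u$ cancel on the positive real axis. Hence this combination
is a multiple of the outgoing solution. Moreover, $\tilde u$ decays in the direction~$\arg r=-3\pi/4$.

According to~\eqref{yeq}, the equation for the vector~$\hat X=\exp(-i\int_\rho^rK/\Delta)\,(y,X_-)$ is
invariant under the reflection
\beq \label{reflect}
\hat X(r)\mapsto\sigma_1\,\overline{\hat X(\overline r)}\:.
\eeq
Clearly, $\hat X$ decays exponentially along a ray if and only if~$u$ does. Therefore, the
solution~$u^*$ with~$(y,X_-)(\rho)=(\overline{z_*},1)$ also decays in the direction~$\arg r=-3\pi/4$,
and consequently~$\tilde u=\tilde u(\rho)\,u^*$. Setting~$\zeta=-e^{2\pi i\nu}\,\tilde u(\rho)$, the
above combination has the values~$(1+\overline{z_*}\zeta,\,z_*+\zeta)$ at~$\rho$. It is non-zero
because~$|z_*|<1$. Its flux equals~$(|\zeta|^2-1)(1-|z_*|^2)$ and must vanish. This
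proves~\eqref{zform} with~$e^{i\phi}=-\tilde u(\rho)$.

Finally, $\tilde u(\rho)$ is obtained from moderate initial values by solving~$u''+Wu=0$ once around
the circle~$|r|=\rho$. This circle has length~$O(\Lambda^2)$, and on it~$|W|\leq C\Lambda^{-2}$.
Gr\"onwall's inequality for~$(u,\Lambda u')$ and its derivatives with respect to the parameters shows
that~$\tilde u(\rho)$ is smooth up to~$\omega=m$ and tame. The same is true for~$\phi$ if we choose
the branch with~$\phi\in[0,2\pi)$ at one point.
\end{proof}

\section{Decomposition of the Radial Resolvent} \label{secres}
For real~$\omega\neq\pm m$, the outgoing solution has non-positive flux by Proposition~\ref{prpinf}.
It is thus linearly independent of~$h$. Consequently, for every continuous~$f$ which vanishes
for~$r\geq R$, the radial equation has a unique regular solution which is outgoing for~$r\geq R$.
We denote its restriction to~$[r_0,R]$ by~$Gf$. Operator norms refer to the supremum norm.

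\begin{Lemma} \label{lemmahigh}
For~$|\omega|\geq\omega_0$ and all real~$k$ and~$\lambda$, the operator~$G$ and its first derivatives
with respect to~$\omega$ and~$\lambda$ are bounded by~$C\,(|\omega|+|k|+|\lambda|)^C$.
\end{Lemma}
\begin{proof}
Locally in the parameters, we fix~$\Lambda$ comparable to~$|\omega|+|k|+|\lambda|$ and
set~$\rho=L\Lambda^2$. By Lemma~\ref{lemmabarrier} and Proposition~\ref{prpinf}~(i), we can apply
case~(A) of Proposition~\ref{prpapriori}. This bounds~$X=Gf$ on~$[r_0,\rho]$. Differentiating the
equation and the boundary condition with respect to a parameter, we see that~$\partial X$ is a regular
solution with a source of size~$C\Lambda^C\sup|X|$ and
with~$\partial X_--z\,\partial y=(\partial z)\,y$ at~$\rho$. We apply Proposition~\ref{prpapriori}
once more.
\end{proof}

Iterating this argument bounds derivatives of any order. For the rest of this section,
$0\leq\omega\leq2\omega_0$, $\lambda=\lambda_{kn}(\omega)$ and~$\Lambda=|n|$. By Lemma~\ref{lemmaang},
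moderate or tame functions of~$(\omega,\lambda)$ become moderate or tame functions of~$\omega$.
We set
\[ E(r)=\exp\Big(2i\int_R^r\frac K\Delta\Big)\:,\qquad
\ell(f)=\int_{r_+}^R\Big(\frac{f_+h_-}{\sqrt\Delta}+\sqrt\Delta\:f_-h_+\Big)\,\frac{dr}{E}\:. \]
By~\eqref{gronwall}, the restriction of~$h$ to~$[r_0,R]$ is tame. So is the functional~$\ell$, because
differentiating~$E$ only produces logarithmic singularities at~$r_+$. For a regular solution~$X$, the
Wronskian~$E^{-1}\sqrt\Delta\,(X_+h_--X_-h_+)$ vanishes at~$r_+$. By~\eqref{yeq}, its derivative is the
integrand of~$\ell(f)$. Thus
\beq \label{wronski}
\sqrt\Delta\:\big(X_+h_--X_-h_+\big)=E\:\ell(f)\qquad\text{for~$r\geq R$}\:.
\eeq

\begin{Prp} \label{prpdecomp}
Let~$C_*$ be sufficiently large, and set~$I=(m-e^{-C_*\Lambda},m)$. Then for every mode,
\[ Gf=G^\reg f+\big(F^\res+F^\thr\big)\,\ell(f)\,h\:, \]
where the operator~$G^\reg(\omega)$ and the functions~$F^\res(\omega)$ and~$F^\thr(\omega)$ have the
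following properties:
\begin{itemize}[leftmargin=2.5em]
\item[{\rm{(a)}}] $G^\reg$ is smooth and moderate on~$[0,2\omega_0]$.
\item[{\rm{(b)}}] $F^\res\in C^\infty_0((0,m))$, with~$\|F^\res\|_{L^1}\leq
e^{C\Lambda}\Lambda^{-\Lambda/2}$ and~$\|\dot F^\res\|_{L^1}\leq e^{C\Lambda}$.
\item[{\rm{(c)}}] $F^\thr$ vanishes outside~$I$. On~$I$ it has the form
\beq \label{Fthr}
F^\thr=\frac{g\,e^{i\Theta}}{1-\Gamma e^{i\Theta}}\:,\qquad\Theta=2\pi\nu+\phi\:.
\eeq
Here~$g$, $\Gamma$ and~$\phi$ are smooth on~$\overline I$, the function~$g$ vanishes near the left end
point, and~$|\Gamma|<1$. The function~$\phi$ is real and tame, with constants independent of~$C_*$.
The number~$\varepsilon:=1-|\Gamma(m)|^2$ satisfies
\beq \label{eps}
0<\varepsilon\leq e^{C\Lambda}\Lambda^{-\Lambda}\:,\qquad|g(m)|=\varepsilon\:.
\eeq
The functions~$g/\varepsilon$ and~$\dot\Gamma/\varepsilon$ are tame, and
$|1-\Gamma e^{i\theta}|\geq c\,(\varepsilon+|\theta|)$ for~$|\theta|\leq\pi$.
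\end{itemize}
\end{Prp}
\begin{proof}
We first assume that~$\Lambda\geq\Lambda_0$, increasing~$\Lambda_0$ when necessary.
Let~$\chi_1$ be a fixed smooth cutoff function of~$\kappa^2\Lambda^2$ which equals one
for~$|\kappa^2|\Lambda^2\leq C_0$ and vanishes for~$|\kappa^2|\Lambda^2\geq2C_0$.

{\em{Step 1: Away from the threshold.}} The operator~$(1-\chi_1)\,G$ is moderate. For~$\omega>m$, this
follows as in Lemma~\ref{lemmahigh}, using Lemma~\ref{lemmabarrier}~(ii). For~$\omega<m$, we use
Proposition~\ref{prpinf}~(iii) and case~(B) of Proposition~\ref{prpapriori}. Indeed, the barrier
contains~$[R,\infty)$, so that for the outgoing solution, the function~$p_1$ increases to zero on this
interval. Hence~$p_1(\rho)\leq0$, which is the sign condition in~(B).

{\em{Step 2: Matching inside the barrier.}} From now on, $|\kappa^2|\Lambda^2\leq2C_0$
and~$\rho:=c_1\Lambda^2$. For~$r\geq\rho$ we have~$|W|\leq C\Lambda^{-2}$. As at the end of the proof of
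Proposition~\ref{prpinf}, the transfer matrices between~$\rho$, $L\Lambda^2$ and~$L'\Lambda^2$ are
therefore tame. They preserve the flux and commute, up to a phase, with the
reflection~\eqref{reflect}. It follows that Proposition~\ref{prpinf} remains true at the new
radius~$\rho$, if ``moderate'' is replaced by ``tame'' and the bound for~$z_*$ is replaced
by~$|z_*|\leq1-e^{-C\Lambda}$.

Let~$G_0f$ be the regular solution with~$X_-(\rho)=0$. By Lemma~\ref{lemmabarrier}~(iii) and
Proposition~\ref{prpapriori} with~$z=0$, the operator~$G_0$ is moderate. We set
\[ w=\frac{\sqrt\Delta\,h_+}{h_-}\bigg|_{r=\rho}\:,\qquad\eta=\frac{E(\rho)}{h_-(\rho)^2}\:,\qquad
\text{so that}\qquad|\eta|=1-|w|^2\:. \]
By~\eqref{wronski}, the solution~$G_0f$ has~$y(\rho)=E(\rho)\,\ell(f)/h_-(\rho)$. Adding a multiple
of~$h$ and imposing the condition~$X_-=zy$ at~$\rho$, we obtain
\beq \label{rankone}
Gf=G_0f+\frac{\eta\,z}{1-zw}\:\ell(f)\,h\:.
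\eeq

For any~$s\in[R,\rho]$, we can apply Proposition~\ref{prpapriori} on~$[r_0,s]$ with~$z=0$ to the
function~$h/h_-(s)$ and to its $\omega$-derivatives. This shows that~$h_+(s)/h_-(s)$ is moderate,
uniformly in~$s$. In particular, $w$ is moderate. On~$[r_+,R]$, the same quotient is tame
because~$|h_-|\geq1$. Integrating the equation~$(\log h_-)'=(\lambda-imr)\,h_+/h_-$, we conclude that
\beq \label{logtame}
\text{$\log h_-(\rho)$ and~$\log\eta$ are tame}\:.
\eeq
Next, for the solution~$h$, Lemma~\ref{lemmabarrier}~(i) and~\eqref{peq}
give~$p_1'\geq b\,p_0\geq b\,(1+p_1^2)^{1/2}$ on~$[R,c_0\Lambda]$, and~$p_1$ continues to increase up
to~$\rho$. Since~$|p_1(R)|\leq e^{C\Lambda}$ and~$b\geq|\lambda|/r$, it follows
that~$\arsinh p_1(\rho)\geq\Lambda\log\Lambda-C\Lambda$. As~$p_1\leq2|h_-|^2$, we get
\beq \label{small}
|\eta|\leq e^{C\Lambda}\Lambda^{-\Lambda}\:.
\eeq

{\em{Step 3: Near the threshold.}} Let~$\chi_2$ be a tame cutoff function which is supported
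in~$(m-e^{-C_*\Lambda},\infty)$ and equals one for~$\omega\geq m-e^{-C_*\Lambda}/2$. For large~$C_*$,
we have~$\chi_1=1$ on~$I$, and~\eqref{zform} holds there. A direct computation gives
\beq \label{moebius}
\frac{\eta\,z}{1-zw}=\frac{\eta\,z_*}{1-z_*w}+\frac{g_0\,\zeta}{1-\Gamma_0\,\zeta}\:,
\eeq
where
\[ g_0=\eta\:\frac{1-|z_*|^2}{(1-z_*w)^2}\:,\qquad\Gamma_0=\frac{w-\overline{z_*}}{1-z_*w}\:,\qquad
1-|\Gamma_0|^2=|g_0|\:. \]
For~$\omega>m$, only the first summand in~\eqref{moebius} is present. This summand is smooth
across~$\omega=m$, and it is moderate by~\eqref{logtame} and~\eqref{small}. We define
\begin{align*}
G^\reg f&=(1-\chi_1)\,Gf+\chi_1\,G_0f+\chi_1\chi_2\:\frac{\eta\,z_*}{1-z_*w}\:\ell(f)\,h\:, \\
F^\res&=\chi_1\,(1-\chi_2)\:\frac{\eta\,z}{1-zw}\:,\qquad
F^\thr=\chi_2\:\frac{g_0\,\zeta}{1-\Gamma_0\,\zeta}\quad\text{on~$I$}\:.
\end{align*}
Then~(a) holds. The function~$\dot g_0/g_0$ is tame, and~$0<|g_0|\leq e^{C\Lambda}\Lambda^{-\Lambda}$.
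For large~$C_*$, the modulus~$|g_0|$ thus varies on~$I$ by at most a factor two.
Moreover, $|\Gamma_0|\geq1/2$, so that~$\arg\Gamma_0$ is tame. We obtain~(c) by adding~$\arg\Gamma_0$
to~$\phi$ and setting~$\Gamma=|\Gamma_0|=(1-|g_0|)^{1/2}$ and~$g=\chi_2\,g_0\,e^{-i\arg\Gamma_0}$.

{\em{Step 4: The remaining resonances.}} On the support of~$F^\res$, the function~$z$ is tame and has
modulus one. We claim that
\beq \label{monotone}
\partial_\omega\arg(zw)\geq c\:.
\eeq
If~$X$ is a family of solutions of the homogeneous equation, then~$\dot X$ solves~\eqref{radial}
with~$f_+=2i\,(r^2+a^2)X_++\dot\lambda X_-$ and~$f_-=-\dot\lambda X_+$. Hence~\eqref{flux} gives
\[ \im J(X,\dot X)'=-2\,\mathcal{P}\:,\qquad
\mathcal{P}:=(r^2+a^2)\,|X_+|^2+\dot\lambda\,\im\big(\overline{X_+}X_-\big)\:. \]
Using that~$|\dot\lambda|\leq|a|$ and~$2|a|\sqrt\Delta\leq r^2+a^2$, we find for~$r>r_+$
\[ \mathcal{P}\geq\frac{r^2+a^2}{2}\:|X_+|^2-|a|\,|X_+|\,\big(|X_-|-|y|\big)\:. \]
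For the outgoing solution, $|X_-|=|y|$ and thus~$\mathcal{P}\geq|y|^2/2$. Integrating from~$\rho$ to
infinity, we obtain
\[ \partial_\omega\arg z=\frac{\im J(X,\dot X)(\rho)}{|y(\rho)|^2}
\geq\int_\rho^\infty\frac{p_0(r)}{p_0(\rho)}\:dr\geq c\:, \]
because~$|p_0'|\leq2b\,p_0\leq Cp_0$ for~$r\geq\rho$. For the solution~$h$ we have~$|X_-|-|y|\leq1$, and
thus~$\mathcal{P}\geq-1/2$. Since~$J(h,\dot h)$ vanishes at~$r_+$, it follows that
\[ \rho\geq\im J(h,\dot h)(\rho)
=\partial_\omega\arg h_-(\rho)-\big(|\eta|^{-1}-1\big)\,\partial_\omega\arg w\:. \]
By~\eqref{logtame} and~\eqref{small}, this gives~$\partial_\omega\arg w\geq-e^{C\Lambda}\Lambda^{-\Lambda}$,
proving~\eqref{monotone}.

We now cover the support of~$F^\res$ by~$e^{C\Lambda}$ intervals, on each of which the
phase~$\theta:=\arg(zw)$ varies by at most one, and~$|\eta|$ agrees with a constant~$\eta_0$ up to a
factor two. On such an interval,
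\[ |F^\res|\leq\frac{C\,\eta_0}{\eta_0+\dist(\theta,2\pi\Z)}\:,\qquad
|\dot F^\res|\leq\frac{e^{C\Lambda}\,\eta_0}{\big(\eta_0+\dist(\theta,2\pi\Z)\big)^2}\:. \]
By~\eqref{monotone}, we can take~$\theta$ as the integration variable. We find that the integrals
of~$|F^\res|^2$ and~$|\dot F^\res|$ over the interval are at most~$C\eta_0$ and~$e^{C\Lambda}$,
respectively. Together with~\eqref{small}, this gives~(b).

For the finitely many modes with~$\Lambda<\Lambda_0$, no uniformity is needed. We take~$\chi_1\equiv1$
and~$\rho=L\Lambda^2$ and use~\eqref{rankone} and~\eqref{moebius} as before. The term
with the factor~$1-\chi_2$ is smooth and is included in~$G^\reg$, so that~$F^\res=0$. Then~(c) holds
with~$\Gamma=\Gamma_0$ and~$g=\chi_2\,g_0$.
\end{proof}

\section{An Integral Representation of the Solution} \label{seccauchy}
We return to the Cauchy problem~\eqref{cauchy}. Let~$\chi(t)$ be a smooth function which vanishes
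for~$t\leq1/2$ and equals one for~$t\geq1$. Then~$\chi\Psi$ solves~\eqref{system} with the
source~$\chi'\,\T\Psi$, which is supported in~$\{0\leq t\leq1,\ r<R\}$. We set
\[ \Phi(\omega)=\int e^{i\omega v}\:\chi'\,\T\Psi\:dv\:,\qquad
f_{kn}(\omega)=\la Y_{kn}(\omega),\Phi(\omega)\ra_{L^2(S^2)}\:. \]
The function~$\Phi$ is a Schwartz function of~$\omega$ with values in the smooth sections
over~$[r_0,R]\times S^2$. By the energy estimates for symmetric hyperbolic systems, each of its
seminorms is bounded by a $C^N$-norm of~$\psi_0$. We will only use finitely many seminorms, and we
write~$\|\psi_0\|$ for a $C^N$-norm which controls them. For~$x=(r,\vartheta,\varphi)\in\scrK$, we
introduce the {\em{threshold contributions}}
\beq \label{Psithr}
\begin{split}
\Psi^+_{kn}(t,x)&=\frac{1}{2\pi}\int_Ie^{-i\omega t}\,F^\thr(\omega)\,Z_{kn}(\omega,x)\,d\omega\:, \\
Z_{kn}(\omega,x)&=e^{-i\omega r}\,\ell(f_{kn})\;h(r)\otimes Y_{kn}(\vartheta,\varphi)\:.
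\end{split}
\eeq
The functions~$Z_{kn}/\|\psi_0\|$ are tame, uniformly in~$x$. The contributions~$\Psi^-_{kn}$ of the
threshold~$\omega=-m$ are defined by the conjugation of Section~\ref{secsep}.

\begin{Prp} \label{prprep}
For every~$\delta>0$, uniformly for~$t\geq1$ and~$x\in\scrK$,
\[ \Psi(t,x)=\sum_\pm\sum_{k,n}\Psi^\pm_{kn}(t,x)+O\big(t^{-1+\delta}\,\|\psi_0\|\big)\:. \]
\end{Prp}
\begin{proof}
We normalize~$\|\psi_0\|=1$ and consider
\[ U(\omega)=\sum_{k,n}(Gf_{kn})\otimes Y_{kn}\:,\qquad
\check U=\frac{1}{2\pi}\int e^{-i\omega v}\,U(\omega)\,d\omega\:. \]
We first prove the asserted formula for~$\check U$, and then we show that~$\check U=\chi\Psi$.

Let~$|\omega|\geq\omega_0$. In this range the angular eigenvalues may be very close to each other, and
we therefore avoid differentiating the eigenfunctions. Let~$\Pi_{kn}$ be the projection onto~$Y_{kn}$,
let~$G_{kn}$ be the operator~$G$ for~$\lambda=\lambda_{kn}$, and indicate by a tilde that a quantity is
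evaluated at a nearby frequency~$\tilde\omega$. Then
\[ U-\tilde U=\sum_{k,n}G_{kn}\,\Pi_{kn}\,(\Phi-\tilde\Phi)
+\sum_{k,n,n'}\big(G_{kn}-\tilde G_{kn'}\big)\,\Pi_{kn}\,\tilde\Pi_{kn'}\,\tilde\Phi\:. \]
By Lemma~\ref{lemmahigh},
\[ \|G_{kn}-\tilde G_{kn'}\|\leq C\,(|\omega|+|n|+|n'|)^C\:
\big(|\omega-\tilde\omega|+|\lambda_{kn}-\tilde\lambda_{kn'}|\big)\:, \]
and the eigenvalue equations give
\[ (\lambda_{kn}-\tilde\lambda_{kn'})\:\Pi_{kn}\,\tilde\Pi_{kn'}
=(\omega-\tilde\omega)\:\Pi_{kn}\:a\sin\vartheta\,\sigma_1\:\tilde\Pi_{kn'}\:. \]
We sum over~$n$ with the help of~\eqref{Yest}, at the cost of a fixed power of~$|n'|+|\omega|$. Then we
sum over~$k$ and~$n'$, using~\eqref{Yest} and the rapid decay of~$\Phi$. We conclude that~$U$ is locally
Lipschitz, and that~$U$ and~$\dot U$ are~$O(\omega^{-2})$, uniformly on~$[r_0,R]\times S^2$. After a
smooth cutoff, one integration by parts shows that these frequencies contribute~$O(1/t)$.

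For~$|\omega|\leq2\omega_0$ we apply Proposition~\ref{prpdecomp}. By Lemma~\ref{lemmaang}, the terms
involving~$G^\reg$ sum to a $C^1$-function, which again contributes~$O(1/t)$. The term
involving~$F^\res$ contributes at most
\[ e^{C\Lambda}\,\min\big(\Lambda^{-\Lambda/2},\,t^{-1}\big)
\leq e^{C\Lambda}\,\Lambda^{-\delta\Lambda/2}\:t^{-1+\delta} \]
(where we assume that~$\delta<1$), and this is summable over the modes. Finally, the $L^1$-norm
of~$F^\thr$ is at most~$e^{C\Lambda}\varepsilon^{1/2}$, as is shown in~\eqref{L2} below. This proves the
formula for~$\check U$. It also shows that~$U$ is integrable.

It remains to identify~$\check U$. According to~\eqref{current}, the
transform~$\hat\Psi(\omega)=\int e^{i\omega v}\chi\Psi\,dv$ is holomorphic for~$\im\omega>0$, and
the norm of~$e^{-i\omega r}\,\hat\Psi$ in~$L^2([r_0,\infty)\times S^2)$ is at most~$C/\im\omega$. Its
distributional boundary value~$\hat\Psi_0$ is the Fourier transform of~$\chi\Psi$. We fix a mode.
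The projection~$\Pi_{kn}$ and the eigenvalue extend holomorphically to a neighborhood of the real axis.
For~$\im\omega>0$ in this neighborhood, $\Pi_{kn}\hat\Psi=X\otimes Y_{kn}$, where~$X$
solves~\eqref{radial} with~$f=f_{kn}$ in the sense of distributions. Square integrability at infinity
implies that~$X$ is outgoing. Moreover, $X_-$ is continuous by the second equation. On each side
of~$r_+$, the function~$X_+$ differs from~\eqref{volterra} by a multiple of a function of modulus at
least~$c\,|r-r_+|^{-1/2}$. Square integrability thus also implies that~$X$ is regular. Since~$h$ and
the outgoing solution are holomorphic near any real~$\omega\neq\pm m$ and are linearly independent
there, $X$ converges to~$Gf_{kn}$ as~$\im\omega\searrow0$, locally uniformly.
Hence~$\Pi_{kn}(\hat\Psi_0-U)=0$ away from~$\pm m$.

By Lemma~\ref{lemmaang}, the expansion of a smooth test function in terms of the~$\Pi_{kn}(\omega)$
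converges together with all $\omega$-derivatives. Therefore, $\hat\Psi_0-U$ is supported
in~$\{\pm m\}$. After testing in the spatial variables, $\chi\Psi-\check U$ is thus a combination
of~$e^{imv}$ and~$e^{-imv}$ with polynomial coefficients. By the Riemann-Lebesgue lemma, it tends to
zero as~$v\rightarrow-\infty$. Hence it vanishes.
\end{proof}

\section{Long-Time Behavior of the Dirac Waves} \label{seclong}
We use the following consequence of the definition of an {\em{exponent pair}} $(\alpha,\alpha')$
(see~\cite[Chapter~3]{GK}). There are numbers~$j_0\in\N$ and~$\delta_0>0$ with the following property.
Let~$N\geq1$ and~$\tau>0$, and let~$\Xi$ be a smooth real function on a subinterval of~$[N,2N]$ whose
derivatives of the orders~$1,\ldots,j_0$ agree with those of~$j\mapsto\tau j^{-2}$ up to a relative
error smaller than~$\delta_0$. Then the sum over the integers in this subinterval satisfies
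\beq \label{exppair}
\Big|\sum_je^{i\,\Xi(j)}\Big|\leq C\,\bigg(\Big(\frac{\tau}{N^3}\Big)^\alpha N^{\alpha'}
+\frac{N^3}{\tau}\bigg)\:.
\eeq
The pair~$(0,1)$ is an exponent pair, and van der Corput's processes
\[ \mathsf{A}(\alpha,\alpha')=\Big(\frac{\alpha}{2\alpha+2},\frac{\alpha+\alpha'+1}{2\alpha+2}\Big)\:,
\qquad\mathsf{B}(\alpha,\alpha')=\Big(\alpha'-\frac12,\alpha+\frac12\Big) \]
map exponent pairs to exponent pairs~\cite[Chapter~3]{GK}. In particular,
\beq \label{pair}
\mathsf{BABA}^2\mathsf{BA}^2\mathsf{B}\,(0,1)=\Big(\frac{11}{53},\frac{33}{53}\Big)
\eeq
is an exponent pair of the form~$(\alpha,3\alpha)$. We fix any exponent pair of this form.

\begin{Lemma} \label{lemmaosc}
Let~$C_*$ be sufficiently large, and let~$I$, $\Theta$ and~$\varepsilon$ be as in
Proposition~\ref{prpdecomp}. Let~$H(\omega,\theta)$ be smooth on~$\overline I\times\R$ and
$2\pi$-periodic in~$\theta$. Assume that~$H$ vanishes near the left end point of~$I$, and that
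\beq \label{Hbound}
|\partial_\omega^i\partial_\theta^jH|\leq\frac{B\,\varepsilon}{(\varepsilon+|\theta|)^{1+j}}
\qquad\text{for~$i,j\in\{0,1\}$ and~$|\theta|\leq\pi$}\:.
\eeq
Then the function~$u(t)=\int_Ie^{-i\omega t}\,H(\omega,\Theta(\omega))\,d\omega$ satisfies
for~$t,T\geq1$ the estimates
\begin{align}
|u(t)|&\leq CB\,\min\big(\varepsilon^{\frac12},\;t^{\alpha-1}\log(2t)\big) \label{upoint} \\
\int_T^\infty|u(t)|^2\,dt&\leq CB^2\,\varepsilon^{\frac13}\,T^{-\frac23}\:. \label{umean}
\end{align}
\end{Lemma}
\begin{proof}
We may assume that~$B=1$. Setting~$s=m-\omega$ and~$\Theta_0=2\pi\gamma(m)/\sqrt{2m}$, we have
\beq \label{Theta}
\Theta=\frac{\Theta_0}{\sqrt s}+\phi_1(\sqrt s)\:,\qquad\phi_1(0)=\phi(m)\:,
\eeq
where all derivatives of~$\phi_1$ are bounded by~$e^{C\Lambda}$, independently of~$C_*$.
Thus~$1/\Theta$ is a smooth function of~$\sqrt s$, with the derivative~$1/\Theta_0$ at the origin.
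For large~$C_*$ we can invert this function on~$I$. We obtain
\[ \big|\partial_\Theta^j\big(s-\Theta_0^2\,\Theta^{-2}\big)\big|\leq e^{C_j\Lambda}\,\Theta^{-3-j}\:, \]
again with constants independent of~$C_*$. Since~$\Theta\geq c\,e^{C_*\Lambda/2}$ on~$I$, we can
fix~$C_*$ so large that for all modes and all~$|\theta|\leq\pi$, the
function~$\Xi(j)=t\,s(2\pi j+\theta)$ satisfies the hypothesis of~\eqref{exppair}
with~$\tau=t\,\Theta_0^2/(2\pi)^2$.

With a smooth dyadic partition of unity, we decompose~$H(\omega,\Theta(\omega))$ into the
functions~$H_N=\varsigma(\Theta/N)\,H$, where~$N$ runs over the powers of two
and~$\varsigma\in C^\infty_0((1/2,2))$. We denote the corresponding integrals by~$u_N$.
The support of~$H_N$ consists of~$O(N)$ periods, and on it~$d\omega/d\Theta$ is comparable to~$N^{-3}$.
Hence~\eqref{Hbound} gives
\beq \label{L2}
\|H_N\|_{L^2(d\omega)}\leq C\,\varepsilon^{\frac12}N^{-1}\:,\qquad
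\Big\|\frac{dH_N}{d\omega}\Big\|_{L^2(d\omega)}\leq C\,\varepsilon^{-\frac12}N^2\:.
\eeq
The first inequality shows that~$H(\omega,\Theta(\omega))$ has $L^1$-norm at
most~$C\varepsilon^{1/2}$, which is the first bound in~\eqref{upoint}. By Plancherel's theorem,
\[ \|u_N\|_{L^2((T,\infty))}\leq C\,\min\big(\varepsilon^{\frac12}N^{-1},\;
\varepsilon^{-\frac12}N^2\,T^{-1}\big)\:. \]
The two terms agree if~$N^3=\varepsilon T$. Summing the two geometric series gives~\eqref{umean}.

For the second bound in~\eqref{upoint}, we take~$\Theta=2\pi j+\theta$ with~$j\in\N$
and~$|\theta|\leq\pi$ as the integration variable, and we sum over~$j$ for fixed~$\theta$.
Note that~$e^{-i\omega t}=e^{-imt}e^{i\,\Xi(j)}$. Since~$\alpha'=3\alpha$, all partial sums
of~$e^{i\,\Xi(j)}$ over the support of~$H_N$ are bounded by~$C\,(t^\alpha+N^3/t)$.
The amplitude~$H_N\,d\omega/d\Theta$ has supremum and total variation in~$j$ at most~$CN^{-3}$.
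Summation by parts thus yields
\[ |u_N(t)|\leq C\,\big(t^\alpha N^{-3}+t^{-1}\big)\leq C\,t^{\alpha-1}\qquad\text{if~$N^3\geq t$}\:. \]
If~$N^3<t$, we first integrate by parts,
\[ u_N(t)=\frac{1}{it}\int e^{-i\omega t}\,\Big(\varsigma\,\partial_\theta H
+\varsigma\:\frac{d\omega}{d\Theta}\:\partial_\omega H+\frac{\varsigma'}{N}\:H\Big)\,d\Theta\:. \]
The last two summands have bounded $L^1$-norms. The first summand has supremum and total variation
in~$j$ at most~$C\varepsilon/(\varepsilon+|\theta|)^2$, and the integral of this function
over~$\theta$ is bounded independently of~$\varepsilon$. Summation by parts again
gives~$|u_N(t)|\leq C\,t^{\alpha-1}$. We use this estimate for~$N\leq t$ and the trivial
estimate~$|u_N|\leq CN^{-2}$ for~$N>t$.
\end{proof}

By Proposition~\ref{prpdecomp}~(c), this lemma applies to~$\Psi^+_{kn}(\,.\,,x)$ with
\beq \label{Hdef}
H=\frac{1}{2\pi}\:\frac{g\,e^{i\theta}}{1-\Gamma e^{i\theta}}\:Z_{kn}\qquad\text{and}\qquad
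B=e^{C\Lambda}\,\|\psi_0\|\:,
\eeq
and likewise to~$\Psi^-_{kn}$. Moreover, there are~$4\Lambda$ modes with~$|n|=\Lambda$, so
that~\eqref{eps} implies
\beq \label{summable}
\sum_{k,n}e^{C\Lambda}\,\varepsilon^\delta<\infty\qquad\text{for all~$C,\delta>0$}\:.
\eeq

\begin{proof}[Proof of Theorem~\ref{thmpoint}]
Interpolating between the two bounds in~\eqref{upoint}, we obtain for~$0<\delta<1$
\[ |\Psi^\pm_{kn}(t,x)|\leq e^{C\Lambda}\,\varepsilon^{\delta/2}\,
\big(t^{\alpha-1}\log(2t)\big)^{1-\delta}\,\|\psi_0\|\:. \]
The result follows from~\eqref{summable}, Proposition~\ref{prprep} and~\eqref{pair}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmean}]
The estimate~\eqref{meanbound} follows from Proposition~\ref{prprep}, \eqref{umean}
and~\eqref{summable} by the triangle inequality in~$L^2((T,\infty))$. For the other statements, we may
assume that~$x\in\scrK$. We introduce the seminorm
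\[ \|u\|_*^2=\limsup_{T\rightarrow\infty}\;T^{\frac23}\int_T^\infty|u(t)|^2\,dt\:. \]
Integration by parts shows that the scalar product in~$L^2((T,\infty))$ of two different
functions~$u^\pm_q$ is~$O(1/T)$. Hence for finite linear combinations of the~$u^\pm_q$, the limit
exists and is given by~\eqref{parseval}.

We fix a mode and expand~\eqref{Hdef} in the geometric series
\[ H=\frac{1}{2\pi}\sum_{q=1}^\infty g\,\Gamma^{q-1}\,e^{iq\theta}\,Z_{kn}\:. \]
Since~$\max|\Gamma|<1$, the tail~$q>q_0$ satisfies~\eqref{Hbound} with a constant~$B$ which tends to
zero as~$q_0\rightarrow\infty$. By~\eqref{umean}, its contribution tends to zero in~$\|.\|_*$.
According to~\eqref{Theta}, the $q^\text{th}$ term contributes an integral of the form
\[ e^{-imt}\int_0^\infty\exp\Big(i\,\Big(\frac{q\,\Theta_0}{\sqrt s}+st\Big)\Big)\:\mathfrak{a}(\sqrt s)\:ds
\qquad\text{with}\qquad\mathfrak{a}\in C^\infty_0([0,\infty))\:. \]
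The phase has the unique critical point~$s_0=(q\Theta_0/(2t))^{2/3}$. There it takes the
value~$3s_0t=\Omega_+q^{2/3}t^{1/3}$, and its second derivative is~$3t/(2s_0)$. Outside
of~$[s_0/2,2s_0]$, the reciprocal of the derivative of the phase is monotone and~$O(1/t)$, so that
integration by parts gives a contribution~$O(1/t)$. Near~$s_0$ we rescale~$s$ by~$s_0$ and apply the
stationary phase method with the large parameter~$t^{1/3}$. The integral thus equals
\[ \frac23\,\sqrt{\pi\Omega_+}\;e^{\frac{i\pi}{4}}\,q^{\frac13}\,\mathfrak{a}(0)\:u^+_q(t)
+o\big(t^{-\frac56}\big)\:. \]
We are led to the definition
\beq \label{Aq}
A^+_q(x)=\frac{e^{\frac{i\pi}{4}}}{3}\,\sqrt{\frac{\Omega_+}{\pi}}\;q^{\frac13}\,
\sum_{k,n}g\,\Gamma^{q-1}\,e^{iq\phi}\,Z_{kn}(\omega,x)\,\Big|_{\omega=m}\:,
\eeq
and we define~$A_q^-$ by conjugation. We have shown that~\eqref{profile} holds for
each~$\Psi^\pm_{kn}$ with the corresponding summand of~\eqref{Aq}. By~\eqref{eps}, the $\ell^2$-norm of
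this summand with respect to~$q$ is at most~$e^{C\Lambda}\varepsilon^{1/6}\,\|\psi_0\|$.
By~\eqref{umean}, the same bound holds for~$\|\Psi^\pm_{kn}\|_*$. In view of~\eqref{summable}, we can
sum over the modes. The error term in Proposition~\ref{prprep} has vanishing seminorm. This
proves~\eqref{profile}, and~\eqref{parseval} follows by approximation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmfail}]
We choose~$r_0$ and~$R$ such that the above estimates also hold at~$x$.

{\em{Step 1: A lower bound for the supremum.}} We claim that
\beq \label{sidon}
\sum_{q\text{ squarefree}}|A^+_q(x)|\leq C\:\sup_{t\geq1}\;t^{\frac56}\,|\Psi(t,x)|\:.
\eeq
It suffices to consider one component of~$\Psi$. Given a finite set~$\mathcal{S}$ of squarefree
numbers, we form the Riesz product
\[ \mathfrak{p}(t)=\prod_{q\in\mathcal{S}}\Big(1+\cos\big(\Omega_+\,q^{\frac23}\,t^{\frac13}
+\arg A_q^+\big)\Big)\geq0 \]
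and consider the mean value
\[ \mathfrak{m}(u)=\lim_{T\rightarrow\infty}\frac23\:T^{\frac23}\int_T^\infty u(t)\:t^{-\frac53}\,dt\:. \]
For real~$\omega$ and~$\Omega$, the mean value of~$\exp(i\omega t+i\Omega t^{1/3})$ vanishes
unless~$\omega=\Omega=0$. By a theorem of Besicovitch~\cite{besicovitch}, the cube roots of distinct
cubefree positive integers are linearly independent over~$\mathbb{Q}$. The numbers~$q^2$
with~$q\in\mathcal{S}$ are cubefree. Hence~$\mathfrak{m}(\mathfrak{p})=1$. Moreover, for
any~$q'\in\N$, the number~$(q')^{2/3}$ is an integer multiple of the cube root of a cubefree integer.
Therefore, a relation
\[ (q')^{\frac23}+\sum_{q\in\mathcal{S}}\epsilon_q\,q^{\frac23}=0\qquad\text{with}\qquad
\epsilon_q\in\{-1,0,1\} \]
holds only if~$q'\in\mathcal{S}$, $\epsilon_{q'}=-1$, and all other~$\epsilon_q$ vanish.
Since~$\mathfrak{p}$ is bounded, \eqref{profile} and the Schwarz inequality give
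\[ \mathfrak{m}\big(t^{\frac56}\,e^{imt}\,\Psi\:\mathfrak{p}\big)=\frac12\sum_{q\in\mathcal{S}}|A_q^+|\:. \]
The left side is at most~$\mathfrak{m}(\mathfrak{p})\,\sup t^{5/6}|\Psi|$. This proves~\eqref{sidon}.

{\em{Step 2: Data which excite one mode at the threshold.}} When computing~$\ell(f_{kn})$, we may
replace the function~$\chi(t)$ of Section~\ref{seccauchy} by the Heaviside function. Indeed, this
changes~$f_{kn}$ by the left side of~\eqref{radial}, evaluated for a smooth function~$X$ which vanishes
near~$r=R$, and~$\ell$ annihilates such a source by~\eqref{wronski}. Thus we may
take~$\Phi(\omega)=e^{i\omega r}\,\T\Psi_0$, where~$\Psi_0=\Psi|_{t=0}$.

We let~$k=1/2$ and~$n=\Lambda$, choose~$\varrho\in C^\infty_0((r_1,r_2))$ with integral one, and set
\[ \Psi_0=e^{-imr}\;\T^{-1}\bigg(\frac{\varrho\,E\,\sqrt\Delta}{h_-}\:Y_{kn},\;0\bigg)\bigg|_{\omega=m}\:. \]
Every $C^N$-norm of these data is at most~$e^{C_N\Lambda}$. At~$\omega=m$, we have~$\ell(f_{kn})=1$ for
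the chosen mode, and~$\ell(f_{k'n'})=0$ for all other modes.

The relation~$J(h)=1$ implies that~$|h|\geq c$ on~$[r_0,R]$. The function~$Y_{kn}$ has $L^2$-norm one,
and it is bounded by~$C\Lambda^2$ according to~\eqref{Yest}. Hence~$|Y_{kn}|\geq c$ at some point
whose distance from the poles is at least~$c\Lambda^{-2}$. The coefficients of the angular differential
equation are~$O(\Lambda+1/\sin\vartheta)$. Since~$x$ is off the axis, Gr\"onwall's inequality
yields~$|Z_{kn}(m,x)|\geq e^{-C\Lambda}$. From~\eqref{Aq} and~\eqref{eps} we conclude that
\beq \label{Alower}
|A_q^+(x)|\geq e^{-C\Lambda}\;\varepsilon\:q^{\frac13}\,(1-\varepsilon)^{\frac{q-1}{2}}\:.
\eeq

{\em{Step 3: Conclusion.}} By~\eqref{meanbound}, \eqref{parseval} and~\eqref{Alower}, the linear
mapping~$\psi_0\mapsto A^+_1(x)$ is continuous and non-zero. The complement of its kernel is open and
dense, proving the first statement.

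Suppose that the data with~$\sup_{t\geq1}t^{5/6}|\Psi(t,x)|<\infty$ form a non-meager subset
of~$C^\infty_\scrK(\scrN,S\scrM)$. By the Banach-Steinhaus theorem, there are then~$C$ and~$N$ such
that this supremum is at most~$C\,\|\psi_0\|_{C^N}$ for all data. For the data of Step~2, the right
side of~\eqref{sidon} is thus at most~$e^{C\Lambda}$. On the other hand, the squarefree numbers have
density~$6/\pi^2$. Summing~\eqref{Alower} over those in~$[1/\varepsilon,2/\varepsilon]$ and
using~\eqref{eps}, we see that for large~$\Lambda$, the left side of~\eqref{sidon} is at least
\[ e^{-C\Lambda}\,\varepsilon^{-\frac13}\geq e^{-C'\Lambda}\,\Lambda^{\Lambda/3}\:. \]
Letting~$\Lambda\rightarrow\infty$ gives a contradiction.
\end{proof}

\end{document}
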